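\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\rtt}{\mathbf{0}}
\newcommand{\Poiss}{\mathrm{Poiss}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The frog model on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the frog model with i.i.d.\ $\Poiss(\lambda)$ sleeping particles per vertex. We show that it has a recurrent phase on \emph{every} graph of bounded degree, and hence a phase transition on every non-amenable one. For maximum degree $\Delta$, a density of $(1/e+o(1))\Delta$ suffices for recurrence. The constant $1/e$ is optimal: we prove that the critical density of the $\Delta$-regular tree is asymptotic to $\Delta/e$. We also show that a quasi-transitive graph is amenable if and only if the model is recurrent on it at every positive density.
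\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph with a root $\rtt$. In the frog model with density $\lambda$, one active frog is placed at the root, and independent $\Poiss(\lambda)$ numbers of sleeping frogs are placed at the other vertices. Active frogs follow independent discrete-time simple random walks, and the frogs at a vertex wake up when that vertex is first visited. The model is \emph{recurrent} if almost surely infinitely many frogs reach the root, and \emph{transient} if almost surely finitely many do. It is monotone in $\lambda$, and we write $\lambda_1(G)$ for the supremum of the transient densities (zero if there are none) and $\lambda_2(G)$ for the infimum of the recurrent ones.

On $\mathbb{Z}^d$ the model is recurrent at every positive density \cite{TW,AMPR}. On the $d$-ary tree, Hoffman, Johnson and Junge \cite{HJJ} proved that $0<\lambda_1=\lambda_2<\infty$, and Johnson and Junge \cite{JJ} located the threshold between $0.24d$ and $2.28d$ for large $d$. Galton--Watson trees are treated in \cite{MRGW,MW}. The work closest to ours is that of Michelen and Rosenberg \cite{MR}, who proved that $0<\lambda_1\le\lambda_2<\infty$ for all non-amenable trees of bounded degree, and that $\lambda_1<\lambda_2$ is possible. Their transience argument applies to general non-amenable graphs. Their recurrence argument, like those of \cite{HJJ,JJ,MRGW}, is a bootstrap over subtrees, and they ask on which other graphs non-amenability gives a recurrent phase \cite[Question 4.4]{MR}.

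Hermon \cite[Conjecture 1.3]{Her} had conjectured a phase transition on all non-amenable graphs of bounded degree. More recently Angel, de la Riva, Hermon and Shi \cite{ARHS}, in their study of survival for frogs with finite lifetimes, asked whether frogs with infinite lifetimes visit every vertex of an amenable transitive graph at every density. A dichotomy of this kind is known for the related social network model \cite{HMQS}.

\subsection{Results}

Our main theorem gives a recurrent phase with no assumption on the shape of the graph. We write $\partial B$ for the set of vertices outside $B$ with a neighbor in $B$. A graph of bounded degree is \emph{non-amenable} if $|\partial B|/|B|$ is bounded away from $0$ over finite nonempty sets $B$.

\begin{theorem}\label{thm:main}
Let $G$ have maximum degree $\Delta<\infty$. If
\[
\lambda>\frac{\Delta}{e}+2\sqrt{\Delta\log(e\Delta)},
\]
then the frog model with density $\lambda$ is recurrent, and almost surely every vertex is visited. If $G$ is also non-amenable, then $0<\lambda_1(G)\le\lambda_2(G)<\infty$.
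\end{theorem}

Hermon's conjecture was phrased with a single threshold, which the example in \cite[Lemma 4.2]{MR} rules out in general. Theorem \ref{thm:main} proves it in its two-threshold form. The leading term of the bound cannot be lowered.

\begin{theorem}\label{thm:tree}
Let $\Delta\ge12$, and let $T$ be the $\Delta$-regular tree or the $(\Delta-1)$-ary tree. The frog model on $T$ is transient for $\lambda\le\Delta/e-2$.
\end{theorem}

Thus the critical density of the $d$-ary tree is $(1/e+o(1))d$, which closes the gap left in \cite{JJ}. Moreover, among graphs of given maximum degree, regular trees asymptotically need the most frogs for recurrence.

With unbounded degrees there may be no recurrent phase \cite[Lemma 4.1]{MR}. This obstruction disappears when the number of frogs is proportional to the degree.

\begin{theorem}\label{thm:degree}
Let $G$ be any infinite, connected, locally finite graph, and let $\lambda>\log(1+\sqrt2)=0.881\ldots$ If each non-root vertex $v$ independently receives a Poisson number of frogs with mean at least $\lambda\deg(v)$, then the model is recurrent and almost surely every vertex is visited.
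\end{theorem}

In particular $\lambda_2(G)\le\Delta\log(1+\sqrt2)$, which is the better bound for small $\Delta$.

A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits on $V$. For these graphs we determine exactly when there is a phase transition. This answers the question from \cite{ARHS} mentioned above.

\begin{theorem}\label{thm:transitive}
If $G$ is quasi-transitive, then $\lambda_1(G)=\lambda_2(G)<\infty$, and this common value is positive if and only if $G$ is non-amenable. If $G$ is amenable, then for every $\lambda>0$ almost surely every vertex is visited.
\end{theorem}

The recurrence statements extend to some non-Poisson frog counts (Corollary \ref{cor:other}). In Section \ref{sec:examples} we also answer \cite[Question 4.3]{MR} negatively, by constructing a tree on which random walk has positive speed but the frog model has no transient phase.

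\subsection{Sketch of Recurrence Proof}

Theorems \ref{thm:main} and \ref{thm:degree} are proved by a Peierls argument applied to the final set $A$ of visited vertices.

\begin{enumerate}
\item For $x\notin A$, let $m(x)$ be the mean number of frogs that would first leave $A$ at $x$ if we resampled all the frogs in $A$. In reality none does. Keeping a set $S$ unvisited therefore costs a factor $\exp(-\sum_{x\in S}m(x))$ (Lemma \ref{lem:cost}).

\item If $A\ne V$, there are arbitrarily large connected sets $B\subset A$ containing the root whose unvisited neighbors have total weight $m$ nearly as large as the mean number of frogs in $B$, or larger (Lemma \ref{lem:flux}). This is a deterministic statement, and we find $B$ by running a divisible sandpile.

\item The cost in step 1 is then exponential in the size of $B$. For large $\lambda$ it outweighs the number of choices for $B$ and $S$. Summing over all subsets $S$ of the unvisited boundary, with a small weight per vertex, produces the constant $1/e$.
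\end{enumerate}

\section{Recurrence}\label{sec:recurrence}

In this section the frog counts are independent $\Poiss(\mu(y))$ variables, for an arbitrary function $\mu:V\to[0,\infty)$. There is one additional frog at the root, which we call the \emph{first frog}. The model with density $\lambda$ has $\mu(\rtt)=0$ and $\mu=\lambda$ elsewhere. For a function $\varphi$ on vertices we write $\varphi(B)=\sum_{y\in B}\varphi(y)$; examples are $\mu(B)$ and $\deg(B)$.

\subsection{The cost of an unvisited set}

Let $\Prob_y$ be the law of simple random walk $(X_n)$ from $y$. Sample the paths of all frogs in advance. Apart from the path of the first frog, they form a Poisson process $\Pi$ with intensity $\sum_y\mu(y)\Prob_y$. The set $A$ of visited vertices is the smallest set that contains the range of the first frog and the range of every path of $\Pi$ starting in $A$. It is connected and almost surely infinite. For $S,U\subset V$, put
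\[
h_S(y)=\Prob_y(X_n\in S\text{ for some }n\ge0),\qquad H_U(S)=\sum_{y\in U}\mu(y)h_S(y).
\]
We omit the braces when $S$ is a single vertex.

\begin{lemma}\label{lem:cost}
For every finite deterministic set $S$,
\[
\E\big[e^{H_A(S)};\,A\cap S=\emptyset\big]\le1.
\]
In particular, almost surely $H_A(x)<\infty$ for all $x\notin A$.
\end{lemma}

\begin{proof}
Let $\Pi_S$ consist of the paths of $\Pi$ that meet $S$, and let $A'$ be the visited set after these paths are deleted. Then $A'$ is independent of $\Pi_S$. Given $A'$, the number $N$ of paths of $\Pi_S$ starting in $A'$ is Poisson with mean $H_{A'}(S)$, and is infinite if this mean is infinite. If $A\cap S=\emptyset$, then no path of $\Pi_S$ starts in $A$, so $A=A'$ and $N=0$. The expectation is therefore at most $\E[e^{H_{A'}(S)};N=0]\le1$.
\end{proof}

\begin{lemma}\label{lem:equiv}
Suppose that $\inf_{y\ne\rtt}\mu(y)/\deg(y)>0$. The following events agree up to null sets:
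\begin{enumerate}
\item[(i)] $A=V$;
\item[(ii)] infinitely many active frogs reach the root;
\item[(iii)] $H_A(\rtt)=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, $H_V(\rtt)=\infty$. If the random walk is recurrent, this is clear because $h_\rtt\equiv1$. Otherwise, let $g$ be its Green function. Reversibility gives
\begin{equation}\label{eq:green}
\deg(y)h_\rtt(y)=\deg(\rtt)\,\frac{g(\rtt,y)}{g(\rtt,\rtt)},
\end{equation}
and $\sum_yg(\rtt,y)=\infty$. Hence infinitely many paths of $\Pi$ meet the root, and (i) implies (ii).

Next, fix an ordering of $V$ and reveal the path of the first frog. Repeatedly take the earliest vertex that is known to be visited and has not been examined, and reveal the paths starting there. This lists $A$ as $y_1,y_2,\dots$. Given the past, the expected number of paths from $y_n$ that meet the root is $\mu(y_n)h_\rtt(y_n)$. A sum of nonnegative adapted variables is almost surely finite on the event that the sum of their conditional means is finite. So (ii) implies (iii).

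Finally, $h_x(y)\ge h_\rtt(y)h_x(\rtt)$, so (iii) gives $H_A(x)=\infty$ for all $x$. By Lemma \ref{lem:cost}, this implies (i).
\end{proof}

Thus there is no range of densities in which the model is recurrent but misses some vertices, a possibility raised in \cite{ARHS}.

\subsection{The divisible sandpile}

This subsection is deterministic. On a graph, let $\Lap f(z)=\sum_{z'\sim z}(f(z')-f(z))$. The next proof uses the divisible sandpile of Levine and Peres \cite{LPsand}, together with the standard fact that a sandpile either stabilizes or emits infinite mass from every vertex (see \cite{LMPU}). We include the details.

\begin{lemma}\label{lem:sand}
Let $f$ be a finite nonnegative function on an infinite, connected, locally finite graph with root $\rtt$, and let $\eps>0$. There are finite connected sets $B_n\ni\rtt$, increasing to the whole vertex set, such that
\[
\sum_{z\in B_n}\Lap f(z)\ge-\eps\deg(B_n).
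\]
\end{lemma}

\begin{proof}
Start with the signed mass $\sigma_0=\Lap f+\eps\deg$. Take a sequence $z_1,z_2,\dots$ in which every vertex appears infinitely often. At step $n$, if the mass at $z_n$ is positive, distribute all of it equally among the neighbors of $z_n$; otherwise do nothing. Let $w_n(z)$ be the total mass that $z$ has sent to each of its neighbors in the first $n$ steps. The mass after $n$ steps is $\sigma_n=\sigma_0+\Lap w_n$, and $w_n$ increases to a limit $w$ with values in $[0,\infty]$.

We claim that $w\equiv\infty$. Suppose that $w(z)<\infty$. Since $\sigma_n(z)\le0$ whenever $z_n=z$, passing to the limit gives
\[
\sigma_0(z)+\sum_{z'\sim z}w(z')-\deg(z)w(z)\le0.
\]
So $w$ is finite at the neighbors of $z$. By connectedness it is finite everywhere, and $\Lap(f+w)\le-\eps\deg$. Every vertex then has a neighbor at which $f+w$ is smaller by at least $\eps$. This is impossible because $f+w\ge0$, and the claim follows.

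For large $n$, let $B_n$ be the component of $\rtt$ in the finite set $\{w_n>0\}$. By the claim, these sets exhaust the graph. A vertex that has sent mass has nonnegative mass from then on, so $\sigma_n(B_n)\ge0$. No vertex of $\partial B_n$ has sent any mass, so $\sigma_0(B_n)\ge\sigma_n(B_n)\ge0$. This is the required inequality.
\end{proof}

For $U\subset V$, let $\tau$ be the first time that the walk is outside $U$, and for $x\notin U$ define
\[
m_U(x)=\sum_{y\in U}\mu(y)\,\Prob_y(\tau<\infty,\ X_\tau=x).
\]
The events appearing here are disjoint for different $x$, so
\begin{equation}\label{eq:additive}
H_U(S)\ge m_U(S)\qquad\text{whenever }S\cap U=\emptyset.
\end{equation}

\begin{lemma}\label{lem:flux}
Let $U\ne V$ be an infinite connected set containing $\rtt$, and suppose that $m_U(x)<\infty$ for all $x\notin U$. For every $\eps>0$, there are arbitrarily large finite connected sets $B$ with $\rtt\in B\subset U$ and
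\[
m_U(\partial B\setminus U)\ge\mu(B)-\eps\deg(B).
\]
\end{lemma}

\begin{proof}
Let $g_U(y,z)$ be the expected number of visits to $z$ before time $\tau$ by a walk from $y$. For $z\in U$, set $f(z)=\sum_{y\in U}\mu(y)g_U(y,z)/\deg(z)$. Decomposing according to the last step gives, for $x\notin U$ and $z\in U$,
\[
m_U(x)=\sum_{z'\in U,\ z'\sim x}f(z'),\qquad
\deg(z)f(z)=\mu(z)+\sum_{z'\in U,\ z'\sim z}f(z').
\]
The first identity shows that $f$ is finite somewhere, and the second then shows that it is finite throughout $U$.

Let $k(z)$ be the number of neighbors of $z$ outside $U$. In the subgraph induced by $U$, the second identity reads $\Lap f=kf-\mu$. Apply Lemma \ref{lem:sand} in this subgraph, whose degrees are at most those of $G$. We obtain arbitrarily large finite connected sets $B\ni\rtt$ with
\[
\sum_{z\in B}k(z)f(z)\ge\mu(B)-\eps\deg(B).
\]
By the first identity, the left side is at most $m_U(\partial B\setminus U)$.
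\end{proof}

\subsection{Proof of recurrence}

Let $\mathcal B$ be the family of finite connected sets containing the root. Both recurrence theorems follow from the next criterion.

\begin{prop}\label{pr:criterion}
Let $a,c,s>0$ and $\kappa\in(0,1]$ satisfy
\begin{equation}\label{eq:params}
a+c(1+s)=1,\qquad 1+se^t\ge e^{\kappa t}\quad\text{for all }t\ge0.
\end{equation}
Suppose that there are $\delta>0$ and $C<\infty$ such that
\begin{equation}\label{eq:criterion}
\kappa\mu(B)+|B|\log a+|\partial B|\log c\ge\delta\deg(B)-C\qquad\text{for all }B\in\mathcal B.
\end{equation}
Then $A=V$ almost surely.
\end{prop}

\begin{proof}
Define
\[
Z=\sum_{B\in\mathcal B}\ \sum_{S\subset\partial B}a^{|B|}c^{|\partial B|}s^{|S|}\,e^{H_A(S)}\,\mathbf 1_{\{A\cap S=\emptyset\}}.
\]
By Lemma \ref{lem:cost} and \eqref{eq:params},
\[
\E Z\le\sum_{B\in\mathcal B}a^{|B|}\big(c(1+s)\big)^{|\partial B|}=\sum_{B\in\mathcal B}a^{|B|}(1-a)^{|\partial B|}\le1.
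\]
The last inequality holds because the summand is the probability that $B$ is the cluster of the root in site percolation with parameter $a$. Hence $Z<\infty$ almost surely.

On the event $A\ne V$, Lemma \ref{lem:cost} and \eqref{eq:additive} show that almost surely $U=A$ satisfies the hypotheses of Lemma \ref{lem:flux}. Let $B$ be any of the sets given by that lemma with $\eps=\delta/2$. Keeping only the terms of $Z$ that belong to $B$, and using \eqref{eq:additive}, \eqref{eq:params} and \eqref{eq:criterion}, we get
\[
Z\ge a^{|B|}c^{|\partial B|}\prod_{x\in\partial B\setminus A}\big(1+se^{m_A(x)}\big)
\ge a^{|B|}c^{|\partial B|}e^{\kappa m_A(\partial B\setminus A)}
\ge e^{\delta\deg(B)/2-C}.
\]
Since $B$ can be arbitrarily large, $Z=\infty$. Thus $\Prob(A\ne V)=0$.
\end{proof}

Every $B\in\mathcal B$ spans at least $|B|-1$ edges, so
\begin{equation}\label{eq:boundary}
|\partial B|\le\deg(B)-2|B|+2.
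\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Take $\kappa=s=1$, $c=\sqrt2-1$ and $a=c^2$. These satisfy \eqref{eq:params}. By \eqref{eq:boundary},
\[
|B|\log a+|\partial B|\log c\ge-(\deg(B)+2)\log(1+\sqrt2).
\]
As $\mu(B)\ge\lambda(\deg(B)-\deg(\rtt))$, condition \eqref{eq:criterion} holds with $\delta=\lambda-\log(1+\sqrt2)$. Apply Proposition \ref{pr:criterion} and Lemma \ref{lem:equiv}.
\end{proof}

\begin{proof}[Proof of recurrence in Theorem \ref{thm:main}]
Since $\Delta\ge2$, the number $\kappa=\sqrt{\log(e\Delta)/\Delta}$ lies in $(0,1)$. Take
\[
a=\frac1\Delta,\qquad s=\kappa\Big(\frac1e+\kappa\Big),\qquad c=\frac{1-a}{1+s}.
\]
We have $(1-\kappa)^{(1-\kappa)/\kappa}\le e^{\kappa-1}\le e^{-1}+\kappa=s/\kappa$. The weighted arithmetic--geometric mean inequality therefore gives
\[
1+se^t\ge\Big(\frac1{1-\kappa}\Big)^{1-\kappa}\Big(\frac{se^t}{\kappa}\Big)^{\kappa}\ge e^{\kappa t},
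\]
so \eqref{eq:params} holds. By \eqref{eq:boundary}, $|\partial B|\le(\Delta-1)|B|+1$. Also
\[
\log\frac1a+(\Delta-1)\log\frac1c\le\log\Delta+1+\Delta s=\kappa\Big(\frac\Delta e+2\kappa\Delta\Big).
\]
By hypothesis $\lambda>\Delta/e+2\kappa\Delta$. Since $\mu(B)=\lambda(|B|-1)$ and $\deg(B)\le\Delta|B|$, condition \eqref{eq:criterion} follows. Again apply Proposition \ref{pr:criterion} and Lemma \ref{lem:equiv}.
\end{proof}

\section{Transience}

\subsection{Non-amenable graphs}

Let $\Phi$ be the infimum, over finite nonempty connected sets $B$, of the number of edges leaving $B$ divided by $\deg(B)$. Michelen and Rosenberg \cite[Theorem 3.2]{MR} proved that if $\Phi>0$, then the frog model is transient whenever the frog counts are independent with means at most $\Phi^2/(2-\Phi^2)$. A non-amenable graph of bounded degree has $\Phi>0$, and hence $\lambda_1>0$. This completes the proof of Theorem \ref{thm:main}.

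\subsection{Regular trees}

As in \cite{HJJ}, we use a supermartingale in which the weight of a frog decays exponentially with its depth. We add a term that records how many children of each visited vertex are still unvisited. It accounts for the fact that new frogs become harder to find as these children are used up.

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Put $d=\Delta-1$ and $\gamma=\Delta/e$. The polynomial $x^2-(\Delta-\gamma)x+d$ takes the value $3-(1-2/e)\Delta<0$ at $x=2$. Its larger root $t$ therefore satisfies
\begin{equation}\label{eq:t}
t+\frac dt=\Delta-\gamma,\qquad \frac dt<2<t.
\end{equation}
Let $F(k)=\sum_{j=1}^k(1-\gamma/j)_+$, with $F(0)=0$. Then
\[
F(d)\le\int_\gamma^\Delta\Big(1-\frac\gamma x\Big)\,dx=\Delta-2\gamma.
\]
For $\lambda\le\gamma-2$, this and \eqref{eq:t} give
\begin{equation}\label{eq:budget}
\lambda+F(d)\le\Delta-\gamma-2\le t.
\end{equation}

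Move the active frogs one step at a time, using a queue so that each of them moves infinitely often. This does not change which frogs wake up or which paths they follow. Reveal the number of frogs at a vertex when it is first visited. Let $|v|$ be the depth of $v$, and let $k_n(v)$ be its number of unvisited children after $n$ moves. Define
\[
W_n=\sum_{\text{active frogs}}t^{-|\text{position}|}+\sum_{v\text{ visited}}t^{-|v|}F(k_n(v)),
\]
where both sums are evaluated after $n$ moves.

Suppose that the next frog to move is at $v$, and that $v$ has $k$ unvisited children. If the frog steps to one of these children, then in addition to the change in its own weight, $W_n$ gains in expectation
\[
t^{-|v|}\Big(\frac{\lambda+F(d)}t-\Big(1-\frac\gamma k\Big)_+\Big)\le t^{-|v|}\,\frac\gamma k,
\]
by \eqref{eq:budget}. Such a step has probability $k/\deg(v)$. So these gains contribute at most $t^{-|v|}\gamma/\deg(v)$ to the conditional mean of $W_{n+1}-W_n$, and this bound also holds when $k=0$.

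If $v\ne\rtt$, the conditional mean of $W_{n+1}-W_n$ is therefore at most
\[
\frac{t^{-|v|}}\Delta\Big(t+\frac dt-\Delta+\gamma\Big)=0.
\]
If $v=\rtt$, it is at most $1/t-1+\gamma/d\le-\eta$, where $\eta=1/2-\gamma/d>0$. Since $W_n\ge0$, the expected total number of steps taken from the root is at most $W_0/\eta<\infty$.
\end{proof}

\section{Quasi-transitive graphs}\label{sec:transitive}

Let $G$ be quasi-transitive, and let $O$ be the orbit of the root. Every vertex is within bounded distance of $O$, so the random walk visits $O$ infinitely often. Let $R$ be the transition matrix of its successive visits to $O$. This matrix is irreducible and invariant under automorphisms. It is symmetric, by reversibility and because all vertices of $O$ have the same degree.

It is convenient to use the \emph{homogeneous model}, in which $\mu\equiv\lambda$ at all vertices including the root.

\subsection{A zero--one law and a comparison}

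The following is a version of the zero--one law of Kosygina and Zerner \cite{KZ}.

\begin{lemma}\label{lem:01}
If $\Prob(A=V)>0$ in the homogeneous model, then the model with density $\lambda$ is recurrent and visits every vertex almost surely. Otherwise it is transient.
\end{lemma}

\begin{proof}
The second assertion follows from monotonicity and Lemma \ref{lem:equiv}. For the first, call $x$ \emph{good} if, with the first frog removed from the homogeneous model, waking the frogs at $x$ causes all of $V$ to be visited. The law of $1+\Poiss(\lambda)$ is absolutely continuous with respect to that of $\Poiss(\lambda)$. So each $x\in O$ is good with the same probability $p>0$.

Any fixed infinite set $U\subset O$ almost surely contains a good vertex. To see this, approximate the event that $\rtt$ is good, with error probability at most $\eps$, by an event depending only on the frogs that start in a finite ball. Transport this event to $k$ vertices of $U$ so far apart that the resulting events are independent. The proportion of good vertices among these $k$ is then within $2\eps+k^{-1/2}$ of $p$ in $L^1$. Thus $U$ has no good vertex with probability at most $(2\eps+k^{-1/2})/p$, which can be made arbitrarily small.

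The range of the first frog is independent of $\Pi$ and contains infinitely many vertices of $O$. Hence $A=V$ almost surely in the homogeneous model. Now condition on the event, of positive probability, that no path of $\Pi$ starts at the root, and apply Lemma \ref{lem:equiv}.
\end{proof}

The next comparison is due to Kuulasmaa \cite{Kuu}; see \cite{JJorder} for related comparisons of frog models. A family of sets $(N_x)$ defines a directed graph with an arrow from $x$ to each element of $N_x$.

\begin{lemma}\label{lem:compare}
Let $(N_x)$ and $(N'_x)$ each be an independent family of random subsets of a countable set, indexed by that set. Suppose that $\Prob(N_x\cap S=\emptyset)\le\Prob(N'_x\cap S=\emptyset)$ for all $x$ and all finite $S$. Then, for any $y$, the probability of a directed path from $\rtt$ to $y$ is at least as large for $(N_x)$ as for $(N_x')$.
\end{lemma}

\begin{proof}
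It suffices to consider paths within a fixed finite set. Replace $N'_x$ by $N_x$ one vertex at a time. Given the arrows from all other vertices, the existence of a path is either already decided, or is equivalent to there being an arrow from $x$ into a certain finite set $S$. So no replacement decreases the probability.
\end{proof}

\subsection{Proof of recurrence on amenable graphs}

Let $J$ be a symmetric, automorphism-invariant, nonnegative function on $O\times O$ with finite row sums. In \emph{$J$-percolation}, each pair $\{x,y\}$ is independently open with probability $1-e^{-J(x,y)}$. Write $C_J$ for the cluster of the root. In the \emph{directed version}, we draw independent $\Poiss(J(x,y))$ numbers of arrows from $x$ to $y$, for all ordered pairs. The set reachable from $\rtt$ has the same law as $C_J$. This familiar fact holds because a breadth-first exploration of either set tests each pair in at most one direction.

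We prove the following in Appendix \ref{app:perc}.

\begin{prop}\label{pr:perc}
Suppose that $G$ is amenable, and let $\beta>1$. There are a probability distribution $(a_n)_{n\ge1}$ and a constant $\theta>0$ such that $K=\sum_na_nR^n$ satisfies $\Prob(y\in C_{\beta K})\ge\theta$ for all $y\in O$.
\end{prop}

The point of allowing any $\beta>1$ is that a visited vertex has $1+\lambda$ frogs available on average: its own frogs, and the one that arrived there.

\begin{proof}[Proof of Theorem \ref{thm:transitive}]
Lemma \ref{lem:01} and monotonicity give $\lambda_1=\lambda_2$. By Theorem \ref{thm:main}, this value is finite, and it is positive if $G$ is non-amenable. Suppose now that $G$ is amenable, and fix $\lambda>0$. Take $K$ and $\theta$ from Proposition \ref{pr:perc} with $\beta=1+\lambda$, and work in the homogeneous model.

Record each frog that starts in $O$ only at its visits to $O$. Subsample this record at independent gaps with law $(a_n)$. The result is a Markov chain with transition matrix $K$, whose steps we call \emph{leaps}.

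We explore a subset of $A\cap O$, assigning to each discovered vertex one frog as its \emph{carrier}. Initially the root is discovered, and its carrier is the first frog. Process the discovered vertices in order of discovery. To process $x$, reveal the next leap of its carrier, the number of frogs of $\Pi$ starting at $x$, and the first leap of each of them. Each new vertex reached by these leaps is declared discovered, and one of the frogs that has just landed there becomes its carrier. The other frogs used in this step are discarded.

Given the past, the leaps revealed at $x$ are $1+\Poiss(\lambda)$ independent samples from $K(x,\cdot)$. The discovered set therefore has the law of the set reachable from $\rtt$ in an independent family $(N_x)$ with
\[
\Prob(N_x\cap S=\emptyset)=(1-K(x,S))\,e^{-\lambda K(x,S)}\le e^{-\beta K(x,S)}.
\]
The right side is the corresponding probability for directed $\beta K$-percolation. By Lemma \ref{lem:compare},
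\[
\Prob(y\in A)\ge\Prob(y\in C_{\beta K})\ge\theta\qquad\text{for all }y\in O.
\]

For a finite nonempty $U\subset O$, the ratio $H_{A\cap U}(\rtt)/H_U(\rtt)$ lies in $[0,1]$ and has mean at least $\theta$. It is therefore at least $\theta/2$ with probability at least $\theta/2$. Moreover $H_O(\rtt)=\infty$. This is clear if the random walk is recurrent, and otherwise it follows from \eqref{eq:green}, since the walk spends infinite time in $O$. Letting $U$ increase to $O$, we get $\Prob(H_A(\rtt)=\infty)\ge\theta/2$. Lemmas \ref{lem:equiv} and \ref{lem:01} complete the proof.
\end{proof}

\section{Examples and open questions}\label{sec:examples}

\subsection{Examples}

We first record two consequences for non-Poisson frog counts.

\begin{cor}\label{cor:other}
The frog model is recurrent, and almost surely visits every vertex, in each of the following cases:
\begin{enumerate}
\item[(a)] $G$ is locally finite, and each non-root vertex $v$ holds exactly $\deg(v)$ frogs;
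\item[(b)] $G$ is amenable and quasi-transitive, and the counts are i.i.d.\ and not almost surely zero.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\xi_v$ be the count at $v\ne\rtt$. Set $\mu(v)=\deg(v)$ in case (a), and $\mu(v)=\Prob(\xi_v\ge1)$ in case (b). In both cases $\E(1-h)^{\xi_v}\le e^{-\mu(v)h}$ for $h\in[0,1]$. Apply Lemma \ref{lem:compare}, with $N_v$ the union of the ranges of the frogs from $v$, to compare with the Poisson model with means $\mu$. By Theorems \ref{thm:degree} and \ref{thm:transitive}, every vertex is almost surely visited. Some frog from $v$ hits the root with probability at least $1-e^{-\mu(v)h_\rtt(v)}$, independently over $v$. Since $H_V(\rtt)=\infty$, the second Borel--Cantelli lemma gives recurrence.
\end{proof}

The next example shows that, for transience, positive speed is not a substitute for non-amenability. It contains large supplies of frogs that a single walk rarely meets, but that the frog model finds.

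\begin{prop}\label{pr:speed}
There is a tree of maximum degree $4$ on which simple random walk almost surely has speed $1/3$, and on which the frog model is recurrent for every $\lambda>0$.
\end{prop}

\begin{proof}
Let $T_0$ be the $3$-regular tree, with levels $L_n$. At any positive density, infinitely many frogs wake up on $T_0$. Their paths converge to distinct ends, since harmonic measure has no atoms. Thus $|A\cap L_n|\to\infty$ almost surely. Choose $n_1<n_2<\cdots$ so that, at density $1/k$, we have $\Prob(|A\cap L_{n_k}|<k^4)\le1/k$. Mark each vertex of $L_{n_k}$ independently with probability $k^{-2}$. Form $T$ by attaching a path of $k2^{n_k}$ new vertices to each marked vertex of $L_{n_k}$. We show that almost every marking works.

Deleting the excursions into the attached paths turns a walk on $T$ into a walk on $T_0$. The latter hits a given vertex of $L_n$ with probability $2^{-n}$, so the expected number of marked vertices it hits is $\frac32\sum_kk^{-2}<\infty$. The walk on $T$ therefore makes finitely many excursions, each of finite length, and its speed is $1/3$.

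Fix $\lambda>0$. The frogs starting in $T_0$, with their excursions deleted, define a frog model on $T_0$ that is independent of the marks. Its visited set $A_0$ is contained in $A$. With probability tending to $1$ as $k\to\infty$, the set $A_0$ contains at least $k$ marked vertices of $L_{n_k}$. Condition on the marks and on this model. The path attached to each marked vertex of $A_0$ is entered by an active frog with probability at least $1/4$, independently for different paths.

Label the vertices of one such path $1,2,\dots,\ell$, starting next to its point of attachment $x$. For $j<\ell$, the number of frogs from $\{1,\dots,j\}$ whose walks reach $j+1$ before $x$ is Poisson with mean $\lambda\sum_{i\le j}i/(j+1)=\lambda j/2$. By the Harris inequality, all these numbers are positive with probability at least $\prod_{j\ge1}(1-e^{-\lambda j/2})>0$. In that case the whole path is visited once it is entered. These events involve different frogs for different paths.

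Hence, with probability tending to $1$, some path attached to $L_{n_k}$ is entirely visited. This forces $H_A(\rtt)\ge\lambda k2^{n_k}2^{-n_k}=\lambda k$. So $H_A(\rtt)=\infty$ almost surely. By Lemma \ref{lem:equiv} and Fubini's theorem, almost every marking gives recurrence for all rational $\lambda>0$, and then for all $\lambda>0$ by monotonicity.
\end{proof}

\subsection{Further questions}

Our bounds match to first order in the degree. Two finer points are not settled here.

\begin{question}
Does Theorem \ref{thm:degree} hold for all $\lambda>1/e$? Theorem \ref{thm:tree} shows that no smaller constant is possible.
\end{question}

\begin{question}
Can the error term in Theorem \ref{thm:main} be replaced by an absolute constant, at least for regular trees?
\end{question}

\appendix

\section{Long-range percolation}\label{app:perc}

We prove Proposition \ref{pr:perc}, keeping the notation of Section \ref{sec:transitive}. The idea that sufficiently spread-out percolation behaves like a branching process is classical; see \cite{Pen} for $\mathbb Z^d$ and \cite{ST} for transitive graphs of polynomial growth. Here we are free to use infinitely many scales, so no geometric input is needed to obtain an infinite cluster.

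Let $\delta_n=\sup_{x,y}R^n(x,y)$, which is nonincreasing in $n$. Symmetry, invariance and the Cauchy--Schwarz inequality give $\delta_{2n}=R^{2n}(\rtt,\rtt)$. The chain has an infinite invariant measure, so it is not positive recurrent, and therefore $\delta_n\to0$. Let $\zeta(u)$ be the survival probability of a Galton--Watson process with $\Poiss(u)$ offspring.

\begin{lemma}\label{lem:spread}
Let $J$ be as in Section \ref{sec:transitive}, let $N\ge1$ and $\eps>0$, and put $p=\Prob(|C_J|\ge N)$. For every $k$,
\[
\liminf_{n\to\infty}\Prob\big(|C_{J+\eps R^n}|\ge k\big)\ge p\,\zeta(\eps Np).
\]
\end{lemma}

\begin{proof}
We build a branching process of \emph{seeds}, starting with one at $\rtt$ and using fresh randomness for each seed. A seed at $x$ grows a \emph{block} by exploring directed $J$-percolation from $x$, stopping when $N$ vertices have been found or when the exploration ends. If the block has $N$ vertices, call the seed \emph{fertile}. In that case each vertex $z$ of the block produces $\Poiss(\eps)$ new seeds, at independent locations with law $R^n(z,\cdot)$.

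Each seed is fertile with probability $p$, and a fertile seed has $\Poiss(\eps Np)$ fertile children. So there are infinitely many seeds with probability $p\,\zeta(\eps Np)$.

Reveal the first $k$ seeds and their blocks in breadth-first order, or all of them if there are fewer. Fix $\eta>0$. Since $J$ is invariant and summable, there is an $r$, not depending on $n$, such that a block lies within distance $r$ of its seed with probability at least $1-\eta$. Let $b$ be the largest size of a ball of radius $r$. Given the earlier blocks, a new seed lies at any specified vertex with probability at most $\delta_n$. Hence two of these blocks intersect with probability at most $k(\eta+kNb\,\delta_n)$. This tends to $0$ as $n\to\infty$ and then $\eta\to0$.

Until an intersection occurs, no arrow count has been sampled twice. The construction can thus be coupled with directed $(J+\eps R^n)$-percolation so that, if there is no intersection, the seeds revealed are distinct vertices reachable from $\rtt$. The lemma follows.
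\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:perc}]
\emph{Existence of an infinite cluster.} Choose $\beta_0\in(1,\beta)$ and positive numbers $\eps_1,\eps_2,\dots$ with sum $(\beta-\beta_0)/2$. Choose $\zeta(\beta_0)>p_1>p_2>\cdots$ with limit $p_\infty>0$. Since $\zeta(u)\to1$ as $u\to\infty$, there are integers $N_j\ge j$ with $p_j\zeta(\eps_jN_jp_j)>p_{j+1}$.

Lemma \ref{lem:spread}, with $J=0$, $N=1$ and $\eps=\beta_0$, gives an $n_0$ such that $J_1=\beta_0R^{n_0}$ satisfies $\Prob(|C_{J_1}|\ge N_1)\ge p_1$. Inductively, it gives an $n_j$ such that $J_{j+1}=J_j+\eps_jR^{n_j}$ satisfies $\Prob(|C_{J_{j+1}}|\ge N_{j+1})\ge p_{j+1}$. Define $K$ by
\[
\beta K=\beta_0R^{n_0}+\sum_{j\ge1}\eps_jR^{n_j}+\frac{\beta-\beta_0}2R.
\]
This has the required form, and $\Prob(|C_{\beta K}|=\infty)\ge p_\infty$.

\emph{Uniqueness.} This step is the Burton--Keane argument \cite{BK}, in its long-range form \cite{GKN}. The open graph is almost surely locally finite, and the pairs with $K(x,y)>0$ form a connected graph on $O$. The number of infinite clusters is invariant, hence almost surely constant. Any finitely many clusters can be joined by opening finitely many such pairs, so this number is $1$ or $\infty$.

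Suppose that it is $\infty$. Call a finite set $W$ an \emph{encounter set} if it is connected by its internal open edges, and deleting it from its cluster leaves at least three infinite components. Take a finite $W\subset O$ that is connected through pairs with $K>0$ and meets three infinite clusters with positive probability. Opening those pairs shows that $W$ is an encounter set with some probability $q>0$.

By amenability, there are finite sets $F_n\subset V$ with $|\partial F_n|=o(|F_n|)$. For each fixed $r$, all but $o(|F_n|)$ vertices of $F_n$ have their ball of radius $r$ inside $F_n$. This has two consequences. First, for some $c>0$ and all large $n$, the set $F_n\cap O$ contains at least $c|F_n|$ disjoint images of $W$ under automorphisms. Second, since $K$ is invariant and summable, the number $M_n$ of open edges leaving $F_n\cap O$ satisfies $\E M_n=o(|F_n|)$.

On the other hand, at most $M_n$ of the chosen images are encounter sets. Indeed, in the open graph on $F_n\cap O$, replace each outgoing open edge by an edge to a new terminal vertex, and contract each of these encounter sets to a point. In each component, take a minimal tree joining the terminals. Its leaves are terminals, and each contracted point has degree at least $3$ in one of these trees. A finite forest has at least as many leaves as vertices of degree at least $3$. Taking expectations gives $qc|F_n|\le o(|F_n|)$, a contradiction.

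The infinite cluster is therefore unique. By the Harris inequality, both $\rtt$ and $y$ belong to it with probability at least $p_\infty^2$, and we may take $\theta=p_\infty^2$.
\end{proof}

\end{document}
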